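# Coulomb's law for arbitrary holes in a sea of lozenges

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ciucu proved that the correlation of one monomer and a symmetric family of triangular holes of side two, at the centre of a large hexagon, obeys two-dimensional electrostatics. He conjectured the same law for arbitrary holes. We prove this conjecture, including its error term. The holes may have any shapes, parities and total charge, and the estimate is uniform in their positions. We also determine the multiplicative constant.

## 1. Results

Colour the unit triangles of the triangular lattice black and white according to their orientation. A *hole* is any finite set $P$ of unit triangles, not necessarily connected. Its *charge* is the number of its black triangles minus the number of its white ones. Let $\triangle_Q$ be a lattice triangle of charge $Q$. It has side $|Q|$, and $\triangle_0$ is a lattice point, regarded as the empty hole.

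Let $v_1,v_2,v_3$ be unit lattice vectors with sum zero, and put
$$H_N=\triangle_Q+[0,Nv_1]+[0,Nv_2]+[0,Nv_3].$$
This is the hexagon of charge $Q$, concentric with $\triangle_Q$, whose sides alternate between $N$ and $N+|Q|$. Adding a segment to a convex polygon adds parallelograms, so $H_N\setminus\triangle_Q$ has a lozenge tiling.

Write $\mathrm M$ for the number of lozenge tilings and $G$ for the Barnes function. For a hole $P$ of charge $Q$, define
$$
\omega(P)=c_Q\lim_{N\to\infty}\frac{\mathrm M(H_N\setminus P)}{\mathrm M(H_N\setminus\triangle_Q)},
\qquad
c_Q=\frac{3^{Q^2/8}}{(2\pi)^{|Q|/2}}\,G\!\left(1+\frac{|Q|}2\right)^2. \tag{1}
$$
The correlation in [C1] is $\omega(P)/\omega(P_{\rm ref})$ for a fixed reference configuration $P_{\rm ref}$.

**Theorem 1.**

**(a)** The limit (1) exists for every hole. It does not depend on where $\triangle_Q$ is placed, and $\omega$ is invariant under all symmetries of the lattice.

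**(b)** Let $P_1,\dots,P_n$ be arbitrary holes, with charges $q_1,\dots,q_n$. There is a constant $C$ such that, for all lattice vectors $x_1,\dots,x_n$ with $d=\min_{i\ne j}|x_i-x_j|\ge C$,
$$
\left|\frac{\omega\big(\bigcup_j(P_j+x_j)\big)}{\prod_{i<j}|x_i-x_j|^{q_iq_j/2}}-\prod_j\omega(P_j)\right|\le\frac Cd. \tag{2}
$$
For triangles the constant $\prod_j\omega(P_j)$ equals $\prod_jc_{q_j}$.

**(c)** We have $\omega(P)>0$ if and only if $H_N\setminus P$ has a tiling for some $H_N\supset P$.

### Previous results

- Ciucu [C1, Theorem 2.1] treated one monomer together with triangles of side two. The triangles are placed symmetrically, have prescribed orientations, and recede along rays. The general statement is [C1, Conjecture 14.1].
- In [C2] he treated triangles of even side, and certain strings of triangles of side two, receding along rays. There the correlation is defined through tori.
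- Dubédat [D] proved the Fisher–Stephenson conjecture. His result covers neutral families of unit monomers on the square lattice and on a class of isoradial graphs, with a non-explicit constant.
- Collinear clusters of arbitrary charge on the square lattice were treated in [C4], and further special families in hexagons in [Gi].
- The product form of the constant in (2) and the values $c_Q$ were conjectured, for the torus definition, by Ciucu [C3] and Ciucu–Fischer [CF, §3]. For a core and three equal satellites in a hexagon, [CF, §2] derives the asymptotics conditionally on a conjectured product formula.

### What is new

Theorem 1 proves [C1, Conjecture 14.1] in full. It allows any number of odd holes of any size in general position, and any total charge. It also goes beyond the conjecture in two ways: the mutual distances need not be comparable, and the constant is identified.

In particular, the conditional asymptotic formula of [CF] becomes unconditional. For neutral families of even triangles, $\omega$ is the determinant studied in [C2], so that case is included too. We do not treat the torus definition for odd holes, or the square lattice.

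For comparison with the printed constant in [C1, Theorem 2.1], take $m=0$, $n=1$ there. We obtain $c_1c_2^2/c_5=64/(81\pi^2)$, four times the printed value. The difference is one of normalization: formula (5.1) of [C1] evaluates to $1/4$, rather than $1$, at the reference position.

### Methods

We move one hole at a time and control the change by a two-valued inverse Kasteleyn matrix. This strategy is due to Dubédat [D]; compare [CHI]. The pair of triangle operators below appears in [DN]. Their commutation relation in a hexagon is the $\mathfrak{sl}_2$ structure used by Kuperberg [Ku]. Inequality (14) is a discrete form of the Hardy inequality of [LW]. Toeplitz determinants for collinear monomers go back to [FS].

## 2. Preliminaries

### Coordinates

Let $\zeta=e^{2\pi i/3}$ and $\zeta_j=\zeta^{j-1}$ for $j=1,2,3$. For $p\in\mathbb Z^3$ put
$$z(p)=\frac1{\sqrt3}\sum_jp_j\zeta_j,\qquad \eta_p=\prod_j\zeta_j^{p_j}.$$
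The points with $p_1+p_2+p_3=0,-1,1$ represent, respectively, the black vertices, the white vertices and the faces of the dual honeycomb graph. We identify $p$ with $z(p)\in\mathbb C$. Inequalities between triples are coordinatewise.

With $e_1,e_2,e_3$ the standard basis, define
$$Kf(p)=\sum_jf(p+e_j),\qquad Ef(p)=\sum_jf(p-e_j).$$
If $f$ lives on black vertices, then $Kf$ lives on white vertices and $Ef$ on faces.

The reflection $p\mapsto-p-e_1$ exchanges the colours, $K$ with its transpose $K^t$, and $\eta$ with $\bar\eta$. It negates charges. Thus every statement about black functions has a white counterpart.

### Quoted results

**(F1)** [K1; K2, Theorem 4.3]. The operator $K$ has a real translation-invariant two-sided inverse $S_\emptyset$, with
$$S_\emptyset(b,w)=\operatorname{Re}\frac{\eta_b\bar\eta_w}{\pi(b-w)}+O(|b-w|^{-2}). \tag{3}$$
It equals $1/3$ on edges. For $b_k=k(e_2-e_3)$ and $w_k=b_k-e_1$,
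$$S_\emptyset(b_j,w_k)=g_{j-k},\qquad g_k=\frac1{2\pi}\int_{2\pi/3}^{4\pi/3}e^{ik\theta}\,d\theta. \tag{4}$$

**(F2)** [Go; P, Theorem 2]. In a uniform tiling of the regular hexagon of side $N$, the probability of any lozenge at a fixed position relative to the centre tends to $1/3$.

**(F3)** (Ehrhardt's theorem; see [DIK, Theorem 1.1].) Let $\beta\in\mathbb R\setminus\mathbb Z$ and let $\theta_1,\theta_2$ be distinct angles. Consider the symbol $\prod_{j=1}^2e^{i\beta(\theta-\theta_j-\pi)}$, where $\theta-\theta_j$ is taken in $(0,2\pi)$. Its $t\times t$ Toeplitz determinant is asymptotic to
$$t^{-2\beta^2}\,|e^{i\theta_1}-e^{i\theta_2}|^{2\beta^2}\,G(1+\beta)^2G(1-\beta)^2.$$

Section 8 also uses height functions and the determinantal formula for lozenge probabilities [K1].

### Twisting

Given a hole $P$, draw a cut from each of its vertices to infinity. A *section* is a function whose values change sign when transported across a cut. Let $K_P$ be $K$ acting on real sections, with the vertices of $P$ deleted. Changing the cuts multiplies rows and columns by signs. We omit the subscript when $P$ is clear.

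For a region $H\supset P$ of the same charge as $P$,
$$\mathrm M(H\setminus P)=|\det K_P|_H|. \tag{5}$$
To see this, superpose two matchings. By Euler's formula, a cycle of length $2k$ in the honeycomb encloses $k-1$ vertices modulo $2$. For a cycle of the superposition, the enclosed vertices outside $P$ are matched among themselves. So the cuts contribute the sign $(-1)^{k-1}$, which cancels the sign of the cyclic permutation.

Suppose $P'$ is obtained by changing $P$ inside several separated disks, preserving the charge in each. We can choose the cuts to agree outside the disks. Add isolated edges to either graph so that the numbers of vertices of each colour agree in each disk, and relabel these vertices. Then $K_{P'}=K_P+\sum_jU_j$, where $U_j$ is a finite matrix supported within distance $1$ of the $j$th disk. It depends only on the two configurations in that disk. Hence, if $H\setminus P$ has a tiling,
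$$\frac{\mathrm M(H\setminus P')}{\mathrm M(H\setminus P)}=\Big|\det\Big(I+(K_P|_H)^{-1}\sum_jU_j\Big)\Big|. \tag{6}$$
The inverse is understood to be the identity on the added edges. The determinant has a fixed finite size.

Finally, for a smooth complex section $F$, Taylor's formula gives
$$K(\eta F)(w)=\eta_w\Big(\sqrt3\,\bar\partial F+\tfrac12\partial^2F\Big)(w)+O\Big(\sup_{|z-w|\le1}|\nabla^3F|\Big). \tag{7}$$

## 3. Inversion in the plane

Fix holes $P_1,\dots,P_n$ and let $K$ be the operator of $\bigcup_j(P_j+x_j)$. Let $D_j$ be the disk about $x_j$ of radius $10+\max_{p\in P_j\cup\{0\}}|p|$. We take $d$ large enough to separate these disks. When $n=1$ we take $x_1=0$. **Constants may depend on the shapes $P_j$, but not on the positions $x_j$.**

Write $\langle z\rangle=1+|z|$ and $a_j=q_j/2$, and set
$$\Phi=\prod_j(z-x_j)^{a_j},\qquad W=\prod_j\langle z-x_j\rangle^{a_j},\qquad \rho=\min_j\langle z-x_j\rangle.$$
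Outside the disks, $\Phi$ is a complex section and $|\Phi|\asymp W$. For a complex section $F$, let $[F]$ be the black section equal to $\operatorname{Re}(\eta F)$ outside the disks and to $0$ inside them.

Define Hilbert spaces $X$ of black sections and $Y$ of white sections by
$$\|f\|_X=\|\rho^{-1/2}f/W\|_{\ell^2},\qquad \|h\|_Y=\|\rho^{1/2}h/W\|_{\ell^2},$$
and let $\mathcal D=\{f\in X:Kf\in Y\}$. Their counterparts $X',Y',\mathcal D'$ have the colours exchanged and $W$ replaced by $1/W$. Thus $X'$ is dual to $Y$, and $Y'$ is dual to $X$.

Let $\chi_L$ be a smooth cutoff at scale $L$. For a fixed configuration and large $L$, the $Y$-norm of $K(\chi_Lf)-\chi_LKf$ is bounded by a constant times the $X$-norm of $f$ on $|z|\asymp L$. So finitely supported sections are dense in $\mathcal D$ for the graph norm. In particular,
$$\langle g,Kf\rangle=\langle K^tg,f\rangle\qquad(f\in\mathcal D,\ g\in\mathcal D'). \tag{8}$$

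**Lemma 2.** There are operators $A:Y\to X$ and $B:X\to X$, of norm at most $C$, such that for $f\in\mathcal D$
$$f=AKf+Bf=AKf+BAKf+B^2f,\qquad |B^2f|\le C\|f\|_X\,W/\rho. \tag{9}$$
If $f\in X$ and $|Kf|\le aW\rho^{-5/2}$, then $|f|\le C(a+\|f\|_X)W/\rho$. These statements hold for any fixed exponents $a_j\in q_j/2+\mathbb Z$.

*Proof.* Put
$$k(b,w)=S_\emptyset(b,w)+i\operatorname{Im}\frac{\eta_b\bar\eta_w}{\pi(b-w)},\qquad 
A(b,w)=\operatorname{Re}\Big(\frac{\Phi(b)}{\Phi(w)}k(b,w)\Big),$$
with $A(b,w)=0$ if either vertex lies in a disk. Let $B=I-AK$. Write $\rho'=\rho(b')$ and $\sigma=\langle b-b'\rangle$. We claim that
$$|B(b,b')|\le C\frac{W(b)}{W(b')}\Big(\frac1{\rho'\sigma^2}+\frac1{\rho'^2\sigma}\Big). \tag{10}$$

If $b$ is in a disk, then $B(b,b')=\delta_{bb'}$ and (10) is clear. If $b'$ is within distance $1$ of a disk, then $\rho'\asymp1$ and (10) follows from (3). Otherwise, expand $1/\Phi$ at $b'$:
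$$(AK)(b,b')=\operatorname{Re}\left\{\frac{\Phi(b)}{\Phi(b')}\Big(s_0+\frac{\Phi'(b')}{\sqrt3\,\Phi(b')}s_1+O\big(\rho'^{-2}\max_j|k(b,b'-e_j)|\big)\Big)\right\}. \tag{11}$$
Here $s_0=\sum_jk(b,b'-e_j)$ and $s_1=\sum_j\zeta_jk(b,b'-e_j)$.

Since $\sum\zeta_j=\sum\zeta_j^2=0$, we have $s_1=O(\sigma^{-2})$ and $s_0=\delta_{bb'}+i\tau$, where $\tau=O(\sigma^{-3})$ is real. Moreover,
$$|\operatorname{Im}(\Phi(b)/\Phi(b'))|\le C\,|\Phi(b)/\Phi(b')|\,\sigma/\rho'.$$
This is trivial if $\sigma\ge\rho'/2$, and otherwise follows from $\Phi'/\Phi=O(1/\rho)$. This proves (10).

We next use the elementary estimates
$$\sum_{b'}\sigma^{-1}\rho'^{-3/2}\le C\rho(b)^{-1/2},\qquad
\sum_{b'}\big(\sigma^{-1}\rho'^{-5/2}+\sigma^{-2}\rho'^{-3/2}+\sigma^{-4}\rho'^{-1}\big)\le C\rho(b)^{-1}.$$
They are uniform in the positions because $\rho^{-s}\le\sum_j\langle z-x_j\rangle^{-s}\le n\rho^{-s}$. They hold for either colour.

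After conjugation by the weights, the kernels of $A$ and $B$ are both bounded by $C\rho^{-1/2}\sigma^{-1}\rho'^{-1/2}$. The first estimate and Schur's test, with test function $1/\rho$, bound their norms. The identities in (9) follow by density.

By Cauchy–Schwarz and the second estimate, $|Bf|\le C\|f\|_XW\rho^{-1/2}$. The second estimate also gives
$$|f|\le W\rho^{-1/2}\ \Rightarrow\ |Bf|\le CW/\rho,\qquad |h|\le W\rho^{-5/2}\ \Rightarrow\ |Ah|\le CW/\rho.$$
The remaining assertions follow. ∎

For holomorphic $F$, put
$$F^\sharp=F-\kappa\bar zF'',\qquad \kappa=\frac1{2\sqrt3}.$$
The correction cancels the second-order term in (7). By Cauchy's estimates, for one hole,
$$F=O(|z|^s)\quad\Longrightarrow\quad [F^\sharp]-[F]=O(\langle z\rangle^{s-1}),\quad K[F^\sharp]=O(\langle z\rangle^{s-3}). \tag{12}$$
The same implication holds on $|z|\le R/2$, uniformly in $R$, if its hypothesis holds on $1\le|z|\le3R/4$.

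**Lemma 3.** Consider one hole of charge $q$, and let $\alpha\in q/2+\mathbb Z$. If $f=O(|z|^\alpha)$ and $Kf$ has finite support, then
$$f=[cz^\alpha]+O(\langle z\rangle^{\alpha-1})$$
for a unique $c\in\mathbb C$, which we call the leading coefficient.

*Proof.* Uniqueness holds because $\eta$ takes all three cube roots of unity on the neighbours of a white vertex.

We may assume that $f$ vanishes within distance $1$ of the disk. Apply Lemma 2 with $\Phi=z^{\alpha+1}$, so that $|f|\le CW/\rho$ and $f=AKf+Bf$. By (3), the finite sum $AKf$ has the required form. By (10), the terms of $Bf(b)$ with $|b'|>|b|/2$ contribute $O(|b|^{\alpha-1}\log|b|)$.

For $|b'|\le|b|/2$, subtract $\eta_b\bar\eta_w/(\pi b)$ from $k(b,w)$ in (11). This leaves $s_0$ and $s_1$ unchanged, and reduces $k$ to $O(|b'|/|b|^2)$. Therefore
$$B(b,b')=\operatorname{Re}\big(\eta_bb^\alpha\beta(b')\big)+O\Big(\frac{W(b)}{W(b')\,|b'|\,|b|^2}\Big),$$
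where, by the white version of (7),
$$\beta(b')=-\frac1\pi\sum_{w\sim b'}\frac{\bar\eta_w}{\Phi(w)}=O(|b'|^{-\alpha-3}).$$
The series $\sum\beta(b')f(b')$ converges, and its tail beyond $|b|/2$ is $O(1/|b|)$. Hence $f=[cz^\alpha]+O(|z|^{\alpha-1}\log|z|)$ for some $c$.

To remove the logarithm, apply Lemma 2 with $\Phi=z^\alpha$ to $f-[(cz^\alpha)^\sharp]$. This section lies in the corresponding space $X$. By (12), its image under $K$ is $O(W\rho^{-3})$. It is therefore $O(\langle z\rangle^{\alpha-1})$. ∎

From now on $a_j=q_j/2$. Call a single hole *regular* if $K$ has trivial kernel in $X$ and $K^t$ has trivial kernel in $X'$. By Lemma 2, every element of the first kernel is $O(|z|^{q/2-1})$. By (8), the second kernel is trivial whenever $K\mathcal D$ contains every $\delta_w$.

**Lemma 4.** If $P_1,\dots,P_n$ are regular and $d$ is large, then $K:\mathcal D\to Y$ is bijective, and its inverse satisfies $\|S\|_{Y\to X}\le C$. The inverse of $K^t$ is $S^t$. The same holds for a single regular hole $P$; we write $S_P$ for that inverse.

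*Proof.* We first prove $\|f\|_X\le C\|Kf\|_Y$. Otherwise there is a sequence of configurations with $d\to\infty$, and of sections with $\|f\|_X=1$ and $\|Kf\|_Y\to0$. For $n=1$ the configuration is fixed. By (9),
$$\|f1_{\rho>L}\|_X\le o(1)+C\Big(\sum_{\rho>L}\rho^{-3}\Big)^{1/2}\le o(1)+CL^{-1/2}.$$
So, along a subsequence, a fixed positive part of the norm lies within bounded distance of one $x_j$. Translate by $-x_j$, divide by $W(x_j)$, and take a pointwise subsequential limit. By Fatou's lemma this is a nonzero element of the kernel of $K_{P_j}$ in its space $X$, a contradiction.

The same argument applies to $K^t$. Thus $K$ is injective with closed range, and the annihilator of its range is trivial. The assertion about $S^t$ follows from (8). ∎

For a fixed configuration, the norms are equivalent to those obtained by viewing the union as a single hole. Hence the union in Lemma 4 is itself regular, with the same inverse $S$.

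## 4. The limit of large hexagons

By colour symmetry we may assume $Q\ge0$. Write $Q=\epsilon+2m$ with $\epsilon\in\{0,1\}$. Let $P_0$ be empty if $\epsilon=0$, and the black vertex $0$ if $\epsilon=1$. Black sections are extended by zero to deleted vertices.

### 4.1. Triangles have no black kernel

The black vertices form a triangular lattice. Each of its small triangles is the set of neighbours of a white vertex or of a face. This has three consequences.

*Propagation.* The value of $f$ at any given vertex is determined by its values at two adjacent black vertices and finitely many values of $Kf$ and $Ef$. One solves along a chain of small triangles.

*Differences.* Let $p,p'$ be the opposite vertices of two adjacent small triangles, with centres $w$ and $y$, away from the hole. Comparing values by transport,
$$|f(p)-f(p')|\le|Kf(w)|+|Ef(y)|. \tag{13}$$
The vectors $p-p'$ generate a triangular sublattice of index $3$. Decompose each coset into concentric hexagonal circuits. For the hole $P_0$ with $\epsilon=1$, transport around a large circuit changes the sign. So $2|f(p)|$ is at most the sum of the differences around the circuit through $p$. Cauchy–Schwarz and summation over circuits give, with $\ell^2$ norms,
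$$\sum_{|p|>C}\frac{|f(p)|^2}{|p|^2}\le C\big(\|Kf\|^2+\|Ef\|^2\big)\qquad(\epsilon=1). \tag{14}$$

*Energy.* For the hole $P_0$ and finitely supported $f$, we have $\|Kf\|=\|Ef\|$. Indeed, each square $f(p)^2$ occurs three times on both sides. Each pair of adjacent black vertices belongs to one small triangle of each type. The two transports between them agree unless one of them is deleted, and then the cross term is zero.

**Lemma 5.** If $Q\ge0$, $f=O(|z|^{Q/2-1})$ and $K_{\triangle_Q}f=0$, then $f=0$.

*Proof.* For $Q\le1$ we have $\|E(\chi_Lf)\|=\|K(\chi_Lf)\|=O(L^{-1/2})$, so $Ef=0$. By (13), $|f|$ is constant on each coset far from the origin. It decays, so it vanishes there. By propagation it vanishes everywhere.

Let $Q\ge2$, and write $\triangle_Q=\{p\ge l\}$, where $\sum l_j=1-Q$. All neighbours of a deleted white vertex are deleted, so $Kf=0$ at every white vertex. Move all branch points to one generic point very close to the centre of the triangle.

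We claim that $KEf=EKf$, so that $KEf=0$. Both sides at $p$ sum the values $f(p+e_j-e_k)$. The two transports of such a term differ only if the branch point lies in the rhombus with vertices $p$, $p+e_j$, $p+e_j-e_k$, $p-e_k$. In that case both black vertices of the rhombus are deleted, and the term is zero.

The section $Ef$ vanishes on the faces $y\ge l+(1,1,1)$. Shift all triples by $-e_1$, which turns faces into black vertices. Then $Ef$ becomes a black section in the kernel for a triangle of charge $Q-2$. By Lemma 3 and $E\eta=0$, it is $O(|z|^{Q/2-2})$. By induction $Ef=0$. Since $f$ vanishes at two adjacent black vertices, propagation gives $f=0$. ∎

### 4.2. Charges zero and one

Put
$$l=(1-\epsilon-N,-N,-N),\qquad u=(N,N+\epsilon-1,N+\epsilon-1).$$
The black and white vertices of the box $l\le p\le u$ form the hexagon $H_N$ of charge $\epsilon$. More generally, the box translated by $ke_1$ gives the hexagon $H_{N-k}$ of charge $\epsilon+2k$, with centre independent of $N$.

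**Lemma 6.** The hole $P_0$ is regular, and $(K_{P_0}|_{H_N})^{-1}\to S_{P_0}$ entrywise.

*Proof.* Let $\lambda_j(t)=N^{-1}\sqrt{(u_j-t)(t+1-l_j)}$. On the box define
$$K_Nf(w)=\sum_j\lambda_j(w_j)f(w+e_j),\qquad E_Nf(y)=\sum_j\lambda_j(y_j-1)f(y-e_j).$$
The cross terms in $\|K_Nf\|^2$ and $\|E_Nf\|^2$ agree, as in §4.1. Since
$$N^2\big(\lambda_j(t-1)^2-\lambda_j(t)^2\big)=2t-l_j-u_j,$$
we obtain
$$\|K_Nf\|^2=\|E_Nf\|^2+(1-\epsilon)N^{-2}\|f\|^2. \tag{15}$$

Define $\mu(p)=\prod_j\mu_j(p_j)$ by $\mu_j(0)=1$ and $\mu_j(t+1)=\lambda_j(t)\mu_j(t)$. Then $\mu>0$ on the box and $K(\mu f)=\mu K_Nf$. Both $\lambda_j$ and $\mu$ tend to $1$ pointwise. By (5), $K_N$ is invertible, and it suffices to study $f_N=K_N^{-1}\delta_w$. By (15), $\|E_Nf_N\|\le1$.

Propagation applies to $K_N,E_N$ uniformly on each fixed finite set. So $f_N$ is locally bounded as soon as it is bounded at two adjacent black vertices. For $\epsilon=0$, (F2) shows that $f_N\to1/3$ at the three neighbours of $w$. For $\epsilon=1$, suppose the larger of the two absolute values tends to infinity along a subsequence. Dividing by it yields a nonzero limit with $Kf=Ef=0$. This contradicts (14) and propagation.

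Thus $f_N$ is locally bounded. Every subsequential limit $f$ satisfies $Kf=\delta_w$ and $Ef\in\ell^2$.

If $\epsilon=1$, then (14) says that $f\in X$.

If $\epsilon=0$, let $h=f-S_\emptyset\delta_w$. Then $Kh=0$, and $Eh\in\ell^2$ by (3). Also $KEh=0$. The Fourier multiplier of $K$ vanishes at only two points, so $Eh=0$. Since $h$ vanishes at the neighbours of $w$, we get $h=0$. Again $f\in X$.

So $K\mathcal D$ contains every $\delta_w$. Together with Lemma 5, this shows that $P_0$ is regular and that every subsequential limit equals $S_{P_0}\delta_w$. ∎

### 4.3. Raising the charge

In this subsection $K=K_{P_0}$. Let $V_k$ be the space of black sections $f=O(|z|^{\epsilon/2-1+k})$ for which $Kf$ has finite support. By Lemmas 2 and 6, $K$ maps $V_0$ bijectively onto the finitely supported white sections.

**Lemma 7.** We have $\dim V_m/V_0=2m$. Every $f\in V_m$ is a pointwise limit of sections $f_N$ on the hexagons $l+me_1\le p\le u+me_1$ such that $Kf_N=Kf$ in those hexagons.

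*Proof.* We first show that every $c\in\mathbb C$ is a leading coefficient in $V_0$. Let $\alpha=\epsilon/2-1$ and $h_L=1_{|z|>L}K[cz^\alpha]$. By (7), $|h_L|\le C|c|L^{-1/2}W\rho^{-5/2}$. By Lemmas 2 and 4, the section $[cz^\alpha]-S_{P_0}h_L$ lies in $V_0$ and has leading coefficient $c+O(|c|L^{-1/2})$. The leading coefficients therefore form a dense real subspace of $\mathbb C$, which is all of $\mathbb C$.

Now define
$$Tf(p)=p_1f(p-e_1+e_2)-p_2f(p)$$
outside a fixed disk, and $Tf=0$ inside it. Outside a slightly larger disk,
$$KTf(w)=w_1Kf(w-e_1+e_2)-w_2Kf(w), \tag{16}$$
because the two extra terms $\pm f(w+e_2)$ cancel.

On black vertices $p_1\zeta-p_2=iz(p)$. So $T$ maps $V_k$ to $V_{k+1}$ and multiplies the leading coefficient by $i$. By Lemma 3, the elements of $V_{k+1}$ with leading coefficient zero form $V_k$. Hence
$$V_{k+1}=V_k+TV_k,\qquad \dim V_{k+1}/V_k=2.$$

Call $f$ *$k$-admissible* if it is a pointwise limit of sections $f_N$ on the plane with the following two properties:

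- $f_N(p)=0$ unless $p\le u+ke_1$;
- $Kf_N(w)=0$ for all $w\ge l+ke_1$ outside a finite set independent of $N$.

These sections form a vector space. By Lemma 6, $S_{P_0}\delta_w$ is $0$-admissible. Its approximants $f_{N,w}$, extended by zero, satisfy $Kf_{N,w}=\delta_w$ on all white vertices $\ge l$.

If $f$ is $k$-admissible, then both $f$ and $Tf$ are $(k+1)$-admissible, by (16). So every $f\in V_m$ is $m$-admissible. To make the equation exact, subtract $\sum_w(Kf_N-Kf)(w)f_{N,w}$ from $f_N$, summing over the fixed exceptional set. The coefficients tend to zero. Finally, restrict to the hexagon. ∎

### 4.4. Proof of Theorem 1(a)

**Proposition 8.** The limit (1) exists. It is positive exactly when $P$ is regular, and then $(K_P|_{H_N})^{-1}\to S_P$ entrywise. All triangles are regular.

*Proof.* Translate so that the hexagons are those of Lemma 7. Choose the cuts so that $K_P$, $K_{P_0}$ and $K_{\triangle_Q}$ have the same rows outside a finite set $Z$ of white vertices. Include in $Z$ all white vertices in or adjacent to these holes.

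Let $V$ consist of the sections on all black vertices that are $O(|z|^{Q/2-1})$ and are annihilated by these common rows. By Lemma 7,
$$\dim V=|Z|+2m+\epsilon=|Z|+Q,$$
where $\epsilon$ accounts for the free value on $P_0$.

Let $V^N$ be the kernel of the common rows in $H_N$. These rows are independent, since $H_N\setminus\triangle_Q$ has a tiling. So $\dim V^N=|Z|+Q$ as well. By Lemma 7, a basis of $V$ is a pointwise limit of bases of $V^N$.

Consider the map
$$J_Pf=\big(f|_{P\cap\text{black}},\ K_Pf|_{Z\setminus P}\big).$$
Its target also has dimension $|Z|+Q$. By (5), $\mathrm M(H_N\setminus P)$ is the absolute determinant of the matrix formed by $J_P$ and the common rows. Extend our basis of $V^N$ to a basis of all black sections on $H_N$. The matrix becomes block triangular, and the block of common rows is the same for $P$ and $\triangle_Q$. Therefore
$$\frac{\mathrm M(H_N\setminus P)}{\mathrm M(H_N\setminus\triangle_Q)}
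=\left|\frac{\det J_P|_{V^N}}{\det J_{\triangle_Q}|_{V^N}}\right|
\longrightarrow\left|\frac{\det J_P|_V}{\det J_{\triangle_Q}|_V}\right|.$$
The last denominator is nonzero by Lemma 5.

The limit is positive exactly when $K_P$ has trivial kernel in $X$. Assume this holds. We may enlarge $Z$ to contain any given white vertex $w\notin P$. The solutions of $J_Pf=(0,\delta_w)$ in $V^N$ converge to the solution in $V$. Thus $\delta_w\in K_P\mathcal D$ for all $w$, so $P$ is regular and the inverses converge to $S_P$. ∎

We can now pass to the limit in (6). For regular $P$,
$$\frac{\omega(P')}{\omega(P)}=\Big|\det\Big(I+S_P\sum_jU_j\Big)\Big|. \tag{17}$$

The right side is unchanged if both holes are translated by the same vector. So, for a fixed placement of $\triangle_Q$, there is a positive character $\theta$ of the translation lattice with $\omega(P'+x)=\theta(x)\omega(P')$ for all $P'$ of charge $Q$. Rotation about the centre of $\triangle_Q$ gives $\theta(\zeta x)=\theta(x)$. Hence $\theta(x)^3=\theta(x+\zeta x+\zeta^2x)=1$, and $\theta=1$.

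This proves translation invariance and independence of the placement. Any lattice symmetry maps $(\triangle_Q,H_N)$ to another pair of the same kind. Theorem 1(a) follows. ∎

## 5. The inverse near one hole

Return to $n\ge2$ regular holes with $d$ large. Put
$$R=\min_{j\ge2}|x_1-x_j|,\qquad \xi=\sum_{j\ge2}\frac{q_j}{x_1-x_j}=O(1/R).$$
Translate so that $x_1=0$. On $|z|\le3R/4$, identify sections with those of the single hole $P_1$.

**Lemma 9.** For fixed vertices $b_0,w_0\notin P_1$,
$$S(b_0,w_0)=S_{P_1}(b_0,w_0)+\Lambda(\xi)+O(R^{-2}),$$
where $\Lambda:\mathbb C\to\mathbb R$ is real-linear and depends only on $P_1,b_0,w_0$. For $b$ within bounded distance of $x_j$, $j\ge2$,
$$|S(b,w_0)|\le\frac CR\,\frac{W(x_j)}{W(x_1)}.$$

*Proof.* Write $q=q_1$. Multiply $W$ and $\Phi$ by constants so that $W(0)=1$ and
$$\Phi=z^{q/2}\phi,\qquad \phi=\prod_{j\ge2}(1-z/x_j)^{q_j/2}.$$
This does not affect operator norms. On $|z|\le3R/4$ we have $\phi=1+\xi z/2+O(|z|^2/R^2)$.

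*An approximate column of $S$.* Let $f_1=S_{P_1}\delta_{w_0}$. By Lemmas 2 and 3,
$$f_1=[F_0]+O(\langle z\rangle^{q/2-2}),\qquad F_0=cz^{q/2-1}.$$
Put $F=F_0\phi$. Near the first hole we use
$$f_{\rm in}=f_1+[(F-F_0)^\sharp].$$

For the outer region, note that $F''/F$ is a linear combination, with fixed coefficients, of the functions $1/((z-x_j)(z-x_k))$. The function $1/((z-x)(z-y))$ is the $\bar\partial$-derivative of
$$\frac1{x-y}\Big(\frac{\bar z-\bar x}{z-x}-\frac{\bar z-\bar y}{z-y}\Big)\quad(x\ne y),\qquad\text{or}\qquad \frac{\bar z-\bar x}{(z-x)^2}\quad(x=y).$$
The derivatives of order $s\ge0$ of these functions are $O(\nu^{-1-s})$, where $\nu=\min(|z-x|,|z-y|)$. This is immediate if $x=y$ or $|x-y|\ge\nu/2$, and follows from the mean value theorem otherwise.

So there is a function $\psi$ with $\bar\partial\psi=F''/F$ and $\nabla^s\psi=O(\rho^{-1-s})$ outside the disks. Put
$$f_{\rm out}=[F(1-\kappa\psi)].$$
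By (7), $Kf_{\rm out}=O(W\langle z\rangle^{-1}\rho^{-3})$. In and next to the disks this bound is trivial, since $\rho\asymp1$ there.

Let $\tilde f=\chi f_{\rm in}+(1-\chi)f_{\rm out}$, where $\chi=1$ on $|z|\le R/4$, $\chi=0$ on $|z|\ge R/3$, and $|\nabla\chi|\le C/R$. Then $\tilde f=O(W/\langle z\rangle)$, so $\tilde f\in X$. On $R/5\le|z|\le R/2$ we have $f_{\rm in}-f_{\rm out}=O(R^{q/2-2})$.

Set $f_\xi=[(c\xi z^{q/2}/2)^\sharp]$, which is real-linear in $\xi$. By (12), $Kf_\xi=O(R^{-1}\langle z\rangle^{q/2-3})$, and the residual $r=K\tilde f-\delta_{w_0}$ satisfies
$$
r=\begin{cases}
Kf_\xi+O(R^{-2}\langle z\rangle^{q/2-2}),&|z|\le R/5,\\
O(WR^{-3}),&R/5\le|z|\le R/2,\\
O(W|z|^{-1}\rho^{-3}),&|z|\ge R/2.
\end{cases} \tag{18}
$$
In particular $|r|\le CR^{-1}W\rho^{-2}$, so $\|r\|_Y\le C/R$. By Lemma 4,
$$S\delta_{w_0}=\tilde f-Sr,\qquad \|Sr\|_X\le C/R.$$
This proves the second assertion.

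*Pairing with an approximate row.* Apply the white version of the construction to $g_1=S_{P_1}^t\delta_{b_0}$. It gives a section $\tilde g=O(W^{-1}\langle z\rangle^{-1})$ whose residual $r'=K^t\tilde g-\delta_{b_0}$ satisfies $\|r'\|_{Y'}\le C/R$. Moreover $g_1=O(\langle z\rangle^{-q/2-1})$, and
$$\tilde g=g_1+O(R^{-1}\langle z\rangle^{-q/2})\qquad(|z|\le R/5).$$
By (8),
$$S(b_0,w_0)=\tilde f(b_0)-\langle\tilde g,r\rangle+\langle r',Sr\rangle.$$
The last term is $O(R^{-2})$. The first is $f_1(b_0)+f_\xi(b_0)+O(R^{-2})$.

It remains to evaluate $\langle\tilde g,r\rangle$ using (18). The middle region contains $O(R^2)$ terms of size $O(R^{-4})$. The outer region contributes $O(R^{-2}\sum\rho^{-3})=O(R^{-2})$. In the inner region,
$$\tilde g\,r=g_1Kf_\xi+O(R^{-2}\langle z\rangle^{-3}),\qquad g_1Kf_\xi=O(R^{-1}\langle z\rangle^{-4}).$$
So the first assertion holds with
$$\Lambda(\xi)=f_\xi(b_0)-\langle g_1,K_{P_1}f_\xi\rangle.$$
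Here the pairing is an absolutely convergent sum over the plane with the single hole $P_1$. ∎

## 6. Two opposite holes on a line

Use the vertices $b_k,w_k$ of (4). They lie on opposite sides of one lattice line. For $q\ge1$, the hole $\{b_1,\dots,b_q\}$ forces lozenges that complete it to $\triangle_q$. So its correlation is $c_q$. The same holds for $\{w_1,\dots,w_q\}$.

**Lemma 10.** As $t\to\infty$,
$$\omega(\{b_1,\dots,b_q,w_{t+1},\dots,w_{t+q}\})\sim c_q^2\,t^{-q^2/2}.$$

*Proof.* Join the branch points by cuts along the line. These multiply the edges $b_kw_k$, for $q<k\le t$, by $(-1)^q$.

*Even $q$.* By Jacobi's identity and Lemma 6, the correlation is $|\det(g_{t+k-j})_{j,k=1}^q|$. By Andréief's identity, the determinant is
$$\frac1{q!(2\pi)^q}\int_{[2\pi/3,4\pi/3]^q}\prod_{j<k}4\sin^2\frac{\theta_j-\theta_k}2\ \prod_je^{it\theta_j}\,d\theta_j.$$
For $t>q$, deform each interval to the two upward vertical rays from its endpoints. Rescale the imaginary parts by $t$ and use dominated convergence. A term with $k$ variables on the first ray has order $t^{-k^2-(q-k)^2}$, so the terms with $k=q/2$ dominate. Each pair of variables on different rays contributes a factor tending to $3$. The Laguerre integral
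$$\int_{\mathbb R_+^k}\prod_{j<j'}(s_j-s_{j'})^2e^{-\sum s_j}\,ds=k!\,G(k+1)^2$$
now gives the absolute value $(2\pi)^{-q}3^{q^2/4}G(1+q/2)^4t^{-q^2/2}(1+o(1))$, as required.

*Odd $q$.* In the untwisted matrix of the hexagon, add $-2$ to the entries $(w_k,b_k)$ for $q<k\le t$. Add indeterminates $y_j$ to the entries $(w_{t+j},b_j)$ for $1\le j\le q$. The coefficient of $y_1\cdots y_q$ in the determinant is, up to sign, the determinant in (5). Divide by the original determinant and apply Lemma 6. The correlation is
$$2^{-q}\big|\det(\delta_{jk}-2g_{j-k})_{1\le j\le t,\ q<k\le t+q}\big|.$$

This is a Toeplitz determinant with symbol $e^{-iq\theta}(1-2\cdot1_{[2\pi/3,4\pi/3]})$. Up to a constant of modulus one, this is the symbol of (F3) with $\beta=-q/2$, $\theta_1=2\pi/3$ and $\theta_2=4\pi/3$. So the correlation is asymptotic to
$$2^{-q}\,3^{q^2/4}\,G(1+q/2)^2G(1-q/2)^2\,t^{-q^2/2}.$$
Finally, $G(s+1)=\Gamma(s)G(s)$ and the reflection formula for $\Gamma$ give $|G(1-q/2)|=\pi^{-q/2}G(1+q/2)$. ∎

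## 7. Proof of Theorem 1(b)

Assume first that the holes $P_j$ are regular, and put
$$\Omega(x_1,\dots,x_n)=\omega\Big(\bigcup_j(P_j+x_j)\Big)\prod_{i<j}|x_i-x_j|^{-q_iq_j/2}.$$
By Lemma 4 and Proposition 8, $\Omega>0$ for large $d$.

**Step 1: changing shapes.** Let $P_j'$ be any hole of charge $q_j$. Apply (17), and conjugate the matrix by the block scalars $W(x_j)$. By Lemma 9, its off-diagonal blocks are $O(1/d)$. Its diagonal blocks differ by $O(1/d)$ from the one-hole matrices. Therefore
$$\frac{\omega(\bigcup_j(P_j'+x_j))}{\omega(\bigcup_j(P_j+x_j))}=\prod_j\frac{\omega(P_j')}{\omega(P_j)}+O(1/d). \tag{19}$$

**Step 2: moving one hole.** Let $v$ be a unit lattice vector. Apply (17) to the replacement of $P_1$ by $P_1+v$. The one-hole determinant has absolute value $1$, by translation invariance. By Lemma 9, the logarithm of the correlation changes by
$$\mathcal L_{P_1,v}(\xi)+O(R^{-2}), \tag{20}$$
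where $\mathcal L_{P_1,v}$ is real-linear and depends only on $P_1$ and $v$.

We identify this functional by testing it on pairs of holes. Write $\mathcal L_v=\mathcal L_{\{0\},v}$. Take a regular hole $P$ of charge $q$, and a black monomer. Moving $P$ by $v$ has the same effect as moving the monomer by $-v$. Comparing the leading terms in (20) gives $\mathcal L_{P,v}=-q\mathcal L_{-v}$. The case $P=\{0\}$ gives $\mathcal L_v=-\mathcal L_{-v}$. Hence
$$\mathcal L_{P,v}=q\mathcal L_v.$$

The correlation $\omega(\{0,x\})$ of two black monomers is even in $x$, and is invariant under the six honeycomb symmetries fixing $0$. So it is invariant under the dihedral group of order $12$. By (20), $\mathcal L_{\sigma v}(1/\sigma x)=\mathcal L_v(1/x)$ for each $\sigma$ in this group. It follows that
$$\mathcal L_v(\xi)=\lambda\operatorname{Re}(v\xi)$$
for one real constant $\lambda$.

Sum (20) for two opposite monomers moving apart along a lattice line. Their correlation has order $t^{-\lambda}$ at distance $t$. Lemma 10 gives $\lambda=1/2$.

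The change of $\log\prod_{j\ge2}|x_1-x_j|^{q_1q_j/2}$ is also $\frac{q_1}2\operatorname{Re}(v\xi)+O(R^{-2})$. Thus
$$\log\Omega(x_1+v,x_2,\dots,x_n)-\log\Omega(x_1,\dots,x_n)=O(R^{-2}). \tag{21}$$

**Step 3: sending a hole to infinity.** Fix $v$ along the line of Section 6. Apply (21) to two triangles, and then use (19). This gives constants $\gamma(q,q')>0$ such that
$$\lim_{t\to\infty}t^{-qq'/2}\,\omega\big((P+tv)\cup P'\big)=\gamma(q,q')\,\omega(P)\,\omega(P') \tag{22}$$
for all holes $P,P'$ of charges $q,q'$.

Now label the $n$ holes so that $x_1$ is furthest in the direction $v$. Then $|x_1+tv-x_j|^2\ge d^2+t^2$ for $t\ge0$ and $j\ge2$. By (21), sending $x_1$ to infinity in this direction changes $\log\Omega$ by at most
$$C\sum_{t\ge0}\frac1{d^2+t^2}=O(1/d).$$
To evaluate the limit, regard the other holes as one fixed hole and apply (22). This gives, uniformly in the positions,
$$\Omega(x_1,\dots,x_n)=\big(1+O(1/d)\big)\,\gamma(q_1,q_2+\dots+q_n)\,\omega(P_1)\,\Omega(x_2,\dots,x_n). \tag{23}$$

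**Step 4: all the constants $\gamma$ equal one.** Place three triangles at $2tv$, $tv$ and $0$. We may first send away the first one in the direction $v$, or the last one in the direction $-v$. Letting $t\to\infty$ gives
$$\gamma(a,b+c)\,\gamma(b,c)=\gamma(a+b,c)\,\gamma(a,b). \tag{24}$$

Clearly $\gamma(a,0)=1$. Lemma 10 and reflection in the line give $\gamma(a,-a)=1$. Point reflection gives $\gamma(a,b)=\gamma(-b,-a)$.

Taking $c=-a-b$ in (24) yields $\gamma(b,-a-b)=\gamma(a,b)$. Taking $c=-b$ then yields
$$1=\gamma(a+b,-b)\,\gamma(a,b)=\gamma(b,-a-b)\,\gamma(a,b)=\gamma(a,b)^2.$$
So $\gamma=1$.

Induction in (23) proves (2) for regular holes, and in particular for triangles. Formula (19) extends it to arbitrary holes. ∎

## 8. Proof of Theorem 1(c)

Only the "if" direction needs proof. Suppose $H=H_{N_0}$ contains $P$, and $H\setminus P$ has a tiling. Then $\mathrm M(H_N\setminus P)\ge\mathrm M(H_N\setminus H)$. So it suffices to bound below, as $N\to\infty$, the probability that no lozenge crosses $\partial H$ in a uniform tiling of $H_N\setminus\triangle_Q$.

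By Proposition 8, these random tilings converge locally to a determinantal measure $\mathbb P$ with kernel $S=S_{\triangle_Q}$. Fix $\delta>0$, and apply (9) to $S\delta_w$ for $\delta L\le|b|,|w|\le2L$. The term $BA\delta_w(b)$ is $O_\delta(1/L)$ by (10). Also $\|S\delta_w\|_X\le C\rho(w)^{1/2}/W(w)$. Hence
$$S(b,w)=A(b,w)+O_\delta(L^{-1/2}).$$
In this annulus, therefore, each lozenge has probability $1/3+o(1)$. The covariance of two lozenges at distance $s$ is $O_\delta(\langle s\rangle^{-2}+L^{-1})$.

Define the height $h$ of a tiling to be zero at a fixed corner of $\triangle_Q$. Along an edge in a direction $v_j$, it changes by $-2$ if a lozenge covers that edge, and by $1$ otherwise. Heights are multivalued when $Q\ne0$. All tilings have the same period, so maxima and minima of height functions are again height functions. We state bounds on one fixed sheet.

Join a point of modulus about $L$ to the triangle by a lattice path along which the modulus grows linearly. The part within $|z|\le\delta L$ contributes $O(\delta L)$ to the height. By the estimates above, the rest has mean $o(L)$ and variance $o(L^2)$. Heights are Lipschitz, so Chebyshev's inequality at finitely many points gives
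$$\max_{L\le|z|\le L+10}|h(z)|/L\longrightarrow0\quad\text{in probability}. \tag{25}$$

Now add to $H$, successively, the three rays $[0,\infty)v_j$. This divides its complement into three sectors and finitely many half-strips, each tiled by one type of lozenge. Do the same with the rays $[0,\infty)(-v_j)$. Complete both tilings by the same tiling of $H\setminus\triangle_Q$. Their heights $h_+$ and $h_-$ agree on $H$, and
$$h_+(z)\ge|z|-C,\qquad h_-(z)\le-|z|+C.$$

By (25) we can fix $L$ so that $h_-\le h\le h_+$ on the ring $L\le|z|\le L+10$ with $\mathbb P$-probability above $1/2$. The same holds in $H_N$ for all large $N$. On this event, replace $h$ inside the ring by $\max(h_-,\min(h,h_+))$. This function equals $h$ on the ring and $h_+$ on $H$. So it defines a tiling in which no lozenge crosses $\partial H$.

The modification takes place in a fixed finite region, so the number of preimages of any tiling is bounded independently of $N$. The required probability is therefore bounded below. ∎
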